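\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Sp}{\operatorname{Sp}}

\begin{document}

\title{Sharp Bounds for the Roots of Bernstein-Sato Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

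\begin{abstract}
Let $f$ be a polynomial of degree at most $d$ in $n$ variables over a field of characteristic $0$, with arbitrary singularities, and let $b_f(s)$ be its Bernstein-Sato polynomial. G.~Lyubeznik showed that these $b_f(s)$ form a finite set $B(n,d)$, so that one power $f^{-t(n,d)}$ always generates the localization at $f$ over the Weyl algebra. A.~Leykin gave an algorithm that finds $B(n,d)$ and $t(n,d)$ for a given pair $(n,d)$.

We prove that, for every $j$, the $j$-th largest root of $b_f(-s)/(1-s)$ is at most the $j$-th largest spectral number of $x_1^d+\dots+x_n^d$. This yields $t(n,d)=\max\{1,\lfloor n-n/d\rfloor\}$ for all $n$ and $d$. It also shows that the largest degree in $B(n,d)$ is asymptotic to $d^n$ for fixed $n$. More generally, we bound the roots, together with their multiplicities, by the spectrum of the Newton polytope, with no nondegeneracy assumption on $f$. For suitable polytopes all of these inequalities are attained at once.
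\end{abstract}

\maketitle

\section{Introduction}

We fix a field $k$ of characteristic $0$, and write $R_n(k)=k[x_1,\dots,x_n]$ for the polynomial ring and $A_n(k)$ for its ring of differential operators. The Bernstein-Sato polynomial of a nonzero $f\in R_n(k)$ is the monic $b_f(s)\in k[s]$ of least degree such that
\[
b_f(s)f^s\in A_n(k)[s]\cdot f^{s+1}.
\]
Its roots are negative rational numbers \cite{Ka1}. We put $\tilde b_f(s)=b_f(s)/(s+1)$, with the convention that $\tilde b_f=1$ if $f$ is a unit, and write
\[
\tilde b_f(s)=\prod_{\alpha}(s+\alpha)^{m_\alpha(f)}.
\]

G.~Lyubeznik \cite{Ly} proved the finiteness of the set $B(n,d)$ of all $b_f(s)$ with $f$ of degree at most $d$ in $n$ variables, over all fields $k$. He deduced that there is a least integer $t(n,d)$ such that $f^{-t(n,d)}$ generates the $A_n(k)$-module $R_n(k)_f$ for all such $f$. A.~Leykin \cite{Le} asked what $n$ and $d$ alone imply about $b_f(s)$, and answered with an algorithm that lists $B(n,d)$. He computed $B(2,2)$ and $B(2,3)$ and found that $t(2,3)=1$. Our aim is an answer that holds for all $n$ and $d$ at once.

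Replace each factor $(s+\alpha)^m$ of $\tilde b_f(s)$, where $m=m_\alpha(f)$, by the $m$ numbers $\alpha,\alpha+1,\dots,\alpha+m-1$. Arrange all the resulting numbers, with repetitions, as
\[
\eta_1(f)\ge\eta_2(f)\ge\dots\ge\eta_r(f),\qquad r=\deg\tilde b_f .
\]
We call this the \emph{root sequence} of $f$. Note that $\eta_j(f)$ is at least the $j$-th largest root of $\tilde b_f(-s)$, counted with multiplicity. Next let $\sigma_1\ge\sigma_2\ge\dots\ge\sigma_{(d-1)^n}$ be the numbers $(w_1+\dots+w_n)/d$ with integers $1\le w_i\le d-1$. They form the spectrum of the Fermat polynomial $x_1^d+\dots+x_n^d$. We prove (Corollary \ref{cor:fermat}) that every nonzero $f$ of degree at most $d$ satisfies
\begin{equation}\label{eq:main}
r\le(d-1)^n\qquad\text{and}\qquad \eta_j(f)\le\sigma_j\quad(j=1,\dots,r).
\end{equation}
The case $j=1$ says that $\alpha+m_\alpha(f)-1\le n-n/d$ for every root $-\alpha$ of $\tilde b_f$. It determines Lyubeznik's number:
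\begin{equation}\label{eq:t}
t(n,d)=\max\{1,\lfloor n-n/d\rfloor\}.
\end{equation}

We obtain \eqref{eq:main} from an analogue of Kouchnirenko's theorem, in which the degree is replaced by a Newton polytope (Theorem \ref{thm:newton}). That in turn is a case of a statement about linear systems on smooth affine varieties (Theorem \ref{thm:general}). We also show that, for fixed $n\ge2$, the logarithm of $|B(n,d)|$ lies between constant multiples of $d^{n-1}$ and $d^n$ (Theorem \ref{thm:count}). We do not determine its exact order.

The closest earlier results are due to M.~Saito and A.~Varchenko. Saito \cite[Theorem 0.4]{Sa3} proved for arbitrary singularities that $\alpha+m_\alpha(f)-1\le n-\tilde\alpha_f$, where $-\tilde\alpha_f$ is the largest root of $\tilde b_f$. In degree $d$ the number $\tilde\alpha_f$ can be as small as $1/d$, so the uniform bound one gets from this is $t(n,d)\le n-1$ for $n\ge2$. Varchenko \cite{Va} bounded the spectra of the singular points of a projective hypersurface with isolated singularities by the Fermat spectrum; see also \cite{St,NS}. For such hypersurfaces his theorem gives bounds on the roots of the same kind as \eqref{eq:main}. In the present paper $f$ may be nonreduced, its singular locus may have any dimension, and nothing is assumed at infinity.

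The proof borrows Saito's comparison of the Hodge filtration with the filtration that defines $b_f(s)$, and Varchenko's device of adding a power $z^m$ of a new variable. We apply them to the function $(f+z^m)/g$, where $g$ is a general polynomial of degree $d$. Division by $g$ twists the vanishing cycles so that taking their global cohomology becomes an exact and faithful operation. All of $\tilde b_f(s)$ is then visible in one mixed Hodge structure. This structure is a quotient of the limit cohomology of the smooth hypersurfaces $f+z^m=\varepsilon g$, whose Hodge numbers are easy to compute.

\section{Examples and Discussion}\label{sec:examples}

Here we take \eqref{eq:main} for granted, examine how sharp it is, and deduce \eqref{eq:t}.

\begin{example}
For $n=2$ and $d=3$ the Fermat spectrum is $(\frac43,1,1,\frac23)$. The nine elements of $B(2,3)$ listed in \cite{Le} have the root sequences
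\[
(\tfrac43,1,\tfrac23),\quad(\tfrac54,1,\tfrac34),\quad(\tfrac76,\tfrac56),\quad
(1,\tfrac12),\quad(\tfrac23,\tfrac13),\quad(1),\quad(\tfrac12),
\]
and the empty sequence, which occurs for $1$ and for $s+1$.
\end{example}

\begin{example}
Let $f=(x_1\cdots x_n)^a$ with $a\ge2$, so that $d=na$ and $b_f(s)=\prod_{i=1}^a(s+i/a)^n$. All roots lie in $[-1,0)$. Nevertheless $\eta_1(f)=(a-1)/a+n-1=n-n/d$, so the part of \eqref{eq:main} that concerns multiplicities is attained.
\end{example}

\begin{example}\label{ex:BP}
Let $f=x_1^{a_1}+\dots+x_n^{a_n}$ with all $a_i\ge2$. It is classical that $\tilde b_f(-s)$ has simple roots, namely the distinct values of $\sum w_i/a_i$ for $1\le w_i\le a_i-1$. If the $a_i$ are pairwise coprime, these $\prod(a_i-1)$ sums are distinct, even modulo $\ZZ$. The root sequence is then the entire spectrum of the Newton polytope, and every inequality in Theorem \ref{thm:newton} is an equality.

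There are pairwise coprime integers with $d-n\cdot n!<a_i\le d$. Indeed, let $a$ be the largest integer $\le d$ that is congruent to $1$ modulo $n!$, and put $a_i=a-(i-1)n!$. A prime dividing two of these would divide $n!$, which is impossible. For this choice, the number of $\eta_j(f)$ exceeding $\gamma$ and the number of $\sigma_j$ exceeding $\gamma$ are both
\[
d^n\operatorname{Vol}\{y\in[0,1]^n:\ y_1+\dots+y_n>\gamma\}+O_n(d^{n-1}).
\]
Thus \eqref{eq:main} is asymptotically sharp over the whole range of the roots.
\end{example}

\begin{cor}
The largest degree of an element of $B(n,d)$ is at most $(d-1)^n+1$, and for fixed $n$ it equals $d^n+O(d^{n-1})$. \qed
\end{cor}

\begin{cor}
For all $n,d\ge1$ we have $t(n,d)=\max\{1,\lfloor n-n/d\rfloor\}$.
\end{cor}

\begin{proof}
For nonconstant $f$, the element $f^{-t}$ generates $R_n(k)_f$ if and only if $b_f$ has no integer root smaller than $-t$. One direction follows from the functional equation, and the other is \cite[Lemma 1.3]{Wa}. Let $t$ be the asserted value. By \eqref{eq:main}, no root is smaller than $-t$.

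It remains to realize $-t$ as a root. If $t=1$, take $f=x_1$. If $t>1$ and $d=2$, take $f=x_1^2+\dots+x_{2t}^2$. Otherwise $n,d\ge3$, so the interval $[n/d,n-n/d]$ has length at least $1$ and contains $t$. Then $td$ is a sum of $n$ integers between $1$ and $d-1$, and we take the Fermat polynomial.
\end{proof}

For instance, the localization at any cubic $f$ in $30$ variables is generated by $f^{-20}$, and $20$ is optimal. The bound in terms of $n$ alone is $29$.

\section{Twisted Cohomology}

Bernstein-Sato polynomials do not change under field extension, and the coefficients of $f$ generate a field that embeds in $\CC$. So from now on $k=\CC$. Perverse sheaves are algebraically constructible. The nearby and vanishing cycle functors $\psi$ and $\varphi$ are shifted so as to preserve perversity, and $T$ denotes their monodromy.

\begin{defn}
Let $\Xb$ be a smooth connected projective variety of dimension $n\ge1$. Let $P$ be an effective divisor whose support $D$ has simple normal crossings, and suppose that $X=\Xb\setminus D$ is affine. View $W=H^0(\Xb,\cO(P))$ as a space of regular functions on $X$. We call $(\Xb,P)$ \emph{admissible} if $W$ generates $\cO(P)$ and the map $W\to\cO_{X,x}/\mathfrak m_x^3$ is onto for every $x\in X$.
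\end{defn}

The basic example is $\Xb=\mathbb P^n$, with $P$ equal to $d\ge2$ times the hyperplane at infinity. Then $W$ is the space of polynomials of degree at most $d$.

Fix an admissible pair. For $0\ne g\in W$, let $Z_g\subset\Xb$ be the divisor of zeros of $g$ as a section of $\cO(P)$, and let $U_g=X\setminus Z_g$. For $\lambda\in\CC^*$, let $K_\lambda$ be the rank one local system on $\CC^*$ with monodromy $\lambda$, and let $L_\lambda=g^*K_\lambda$ on $U_g$. The vanishing in the next lemma is of a familiar kind (compare \cite{GL}). We shall also need the nonvanishing.

\begin{lem}\label{lem:twist}
Let $S$ be a simple perverse sheaf of $\CC$-vector spaces on $X$. For general $g\in W$ there is a finite set $\Lambda\subset\CC^*$ such that, for $\lambda\notin\Lambda$, the natural maps
\[
H^i_c(U_g,S\otimes L_\lambda)\longrightarrow H^i(U_g,S\otimes L_\lambda)
\]
are isomorphisms, and these spaces are zero for $i\ne0$ and nonzero for $i=0$.
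\end{lem}

\begin{proof}
Choose a Whitney stratification of $\Xb$ adapted to $D$ and $S$. By Bertini's theorem, a general $Z_g$ is smooth and transversal to the strata. Let $j:U_g\to\Xb$ be the inclusion. We claim that $Rj_*(S\otimes L_\lambda)$ vanishes outside $U_g$ for all but finitely many $\lambda$.

Near a point of $Z_g$, the stratified space is topologically the product of $Z_g$ and a disc. In this product $S\otimes L_\lambda$ is an external tensor product whose second factor is $K_\lambda$ on the punctured disc. So the stalk vanishes if $\lambda\ne1$. On $\Xb\setminus Z_g$ the function $1/g$ is regular, with zero set $D\setminus Z_g$. The restriction of $Rj_*(S\otimes L_\lambda)$ to this set is, up to shift, the cone of $T-\lambda$ on $\psi_{1/g}S$. It vanishes unless $\lambda$ is one of the finitely many eigenvalues of $T$. This proves the claim, and hence $H^i_c=H^i$. As $U_g$ is affine, Artin's vanishing theorem leaves only $i=0$.

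Let $\Sigma$ be a smooth dense open subset of the support of $S$ on which $S$ is a shifted local system. Consider the $g\in W$ for which $g|_\Sigma$ has a nondegenerate critical point $x$ with $c=g(x)\ne0$. (If $\Sigma$ is a point, only the condition $c\ne 0$ remains.) These $g$ form a constructible set that is open in the classical topology. It is nonempty because $W$ generates $2$-jets. Hence it contains the general $g$.

For such $g$, the point $x$ is an isolated point of the support of $\varphi_{g-c}S$. Extend $g:X\to\Af^1$ to a proper map, and extend $S$ by zero. The vanishing cycles of the extension over $c$ have a nonzero direct summand supported at $x$. By proper base change, $Rg_!S$ has nonzero vanishing cycles at $c$, and so does one of its perverse cohomology sheaves, say $Q$. Therefore
\[
\chi_c(\CC^*,Q\otimes K_\lambda)=\sum_{c'\in\CC^*}\dim\varphi_{c'}Q>0,
\]
where $\varphi_{c'}Q$ is the space of vanishing cycles at $c'$. A perverse sheaf on $\CC^*$ has compactly supported cohomology only in degrees $0$ and $1$, so the perverse Leray spectral sequence of $g:U_g\to\CC^*$ degenerates. It follows that $H^*_c(U_g,S\otimes L_\lambda)\ne0$.
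\end{proof}

\section{Cyclic Covers}

This section computes the numbers that will serve as upper bounds. The calculation is a variant of the one in \cite{DK}. For an admissible pair and $\gamma\in\RR$, put
\begin{equation}\label{eq:mu}
\mu(\gamma)=\sum_{0\le j\le\gamma}(-1)^j\,
\chi\bigl(\Xb,\ \Omega^{n-j}_{\Xb}(\log D)\otimes\cO(\lfloor(\gamma-j)P\rfloor)\bigr).
\end{equation}
This is a right-continuous step function that vanishes for $\gamma<0$. The sheaves in \eqref{eq:mu} are those that define the irregular Hodge filtration \cite{ESY}, although we make no use of that theory.

Call $g\in W$ \emph{transversal} if $Z_g$ is smooth and $Z_g+D$ is a reduced divisor with simple normal crossings. The transversal $g$ form a dense Zariski open subset of $W$. Let $\zeta=e^{2\pi i/m}$. When the substitution $z\mapsto\zeta z$ acts on a vector space $E$, we write $E_{(\ell)}$ for its $\zeta^\ell$-eigenspace.

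\begin{lem}\label{lem:cover}
Let $g$ be transversal, let $m$ be a prime that divides no coefficient of a component of $P$, and let $Y=\{g+z^m=0\}\subset X\times\Af^1$. For $1\le\ell\le m-1$ and $q\in\ZZ$, the Hodge filtration satisfies
\[
\dim\bigl(H^n(Y,\CC)/F^{n-q+1}\bigr)_{(\ell)}=\mu(n)-\mu(q-\ell/m).
\]
\end{lem}

\begin{proof}
Write $Z=Z_g$. The locus $z=0$ contributes nothing to the eigenspace in question. So $H^*(Y,\CC)_{(\ell)}$ is the de Rham cohomology of the line bundle $\cO_{U_g}z^\ell$, with $dz^\ell=\frac\ell m z^\ell\,dg/g$. The extension of this bundle to $\Xb$ with residues in $[0,1)$ is
\[
\cE=\cO(\lfloor-\tfrac{\ell}{m}P\rfloor)\,z^\ell .
\]
No residue along a component of $D+Z$ is zero. Hence cohomology agrees with compactly supported cohomology, and both are concentrated in degree $n$. In particular $\dim H^n(Y,\CC)_{(\ell)}=(-1)^n\chi(U_g)$.

The Hodge filtration is induced by the stupid filtration of $\Omega^\bullet(\log(D+Z))\otimes\cE$, whose spectral sequence degenerates at $E_1$ \cite[\S3]{EV}. For $q\ge1$, the part of this complex in degrees $\ge n-q+1$ is quasi-isomorphic to
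\[
\Omega^{n-q+1}(\log D)\otimes\cE(Z)\to\Omega^{n-q+2}(\log D)\otimes\cE(2Z)\to\dots\to
\Omega^{n}(\log D)\otimes\cE(qZ),
\]
where forms of negative degree are zero. This is the usual comparison with the pole order filtration along a smooth divisor \cite[II.3.13]{De}. It applies because the residues $\ell/m-i$, $i\ge1$, are nonzero. Since $Z$ is linearly equivalent to $P$, we have $\cE((q-j)Z)\cong\cO(\lfloor(q-\ell/m-j)P\rfloor)$. Taking Euler characteristics gives
\[
\dim F^{n-q+1}H^n(Y,\CC)_{(\ell)}=\mu(q-\ell/m).
\]
For $q\le0$ both sides are zero. Finally, the case $q=n+1$, $\ell=m-1$ gives $(-1)^n\chi(U_g)=\mu(n+1/m)$ for all large primes $m$. Hence $(-1)^n\chi(U_g)=\mu(n)$.
\end{proof}

Now let $\Delta\subset\RR^n_{\ge0}$ be a convex lattice polytope that contains $0,2e_1,\dots,2e_n$, where the $e_i$ are the unit vectors. For $u\in\NN^n$ let $\nu(u)=\min\{c\ge0:u\in c\Delta\}$, and put
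\[
\Sp_\Delta(\tau)=\sum_{I\subset\{1,\dots,n\}}(-1)^{n-|I|}(1-\tau)^{|I|}\sum_{u\in\NN^I}\tau^{\nu(u)}.
\]
This is the Newton spectrum, which is the spectrum at infinity of a general polynomial with Newton polytope $\Delta$; see \cite{Ko,Sab,Do}. It is a finite sum $\sum_j\tau^{\sigma_j(\Delta)}$, which we index so that $\sigma_1(\Delta)\ge\sigma_2(\Delta)\ge\cdots$. The number of its terms is Kouchnirenko's Newton number
\[
\mu_\Delta=\sum_I(-1)^{n-|I|}\,|I|!\operatorname{Vol}_{|I|}(\Delta\cap\RR^I).
\]
For the simplex with vertices $0,a_1e_1,\dots,a_ne_n$ we have $\nu(u)=\sum u_i/a_i$, and therefore
\begin{equation}\label{eq:simplex}
\Sp_\Delta(\tau)=\prod_{i=1}^n\Bigl(\frac{1-\tau}{1-\tau^{1/a_i}}-1\Bigr)
=\prod_{i=1}^n\bigl(\tau^{1/a_i}+\dots+\tau^{(a_i-1)/a_i}\bigr).
\end{equation}

\begin{lem}\label{lem:toric}
There is an admissible pair with $X=\Af^n$ for which $W$ is the space of polynomials with exponents in $\Delta$ and $\mu(\gamma)=\#\{j:\sigma_j(\Delta)\le\gamma\}$.
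\end{lem}

\begin{proof}
The cone of the vertex $0$ in the normal fan of $\Delta$ is the positive orthant. Choose a smooth projective refinement of the fan that does not subdivide this cone. Let $\Xb\supset\Af^n$ be its toric variety, and let $P$ be the globally generated divisor defined by $\Delta$. A ray other than $e_1,\dots,e_n$ has a negative coordinate, so its coefficient in $P$ is positive. Thus $D=\Xb\setminus\Af^n$. The pair is admissible because $W$ contains all polynomials of degree at most $2$.

Let $\Xb_I$ be the closure of the coordinate subspace $\Af^I$, and let $\partial_I$ be its full toric boundary. Taking residues along the coordinate hyperplanes gives an exact sequence
\[
0\to\Omega^{n-j}_{\Xb}(\log D)\to C^0\to C^1\to\cdots,\qquad
C^i=\bigoplus_{|I|=n-i}\Omega^{|I|-j}_{\Xb_I}(\log\partial_I).
\]
The summand indexed by $I$ is a trivial bundle of rank $\binom{|I|}{j}$ on $\Xb_I$. By Demazure vanishing for nef $\QQ$-divisors \cite[Theorem 9.3.5]{CLS},
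\[
\chi\bigl(\Xb_I,\cO(\lfloor cP\rfloor)\bigr)=\#\{u\in\NN^I:\nu(u)\le c\}\qquad(c\ge0).
\]
Substituting in \eqref{eq:mu}, we get
\[
\mu(\gamma)=\sum_I(-1)^{n-|I|}\sum_j(-1)^j\binom{|I|}{j}\,\#\{u\in\NN^I:\nu(u)+j\le\gamma\}.
\]
This is the sum of the coefficients of $\Sp_\Delta$ in degrees at most $\gamma$.
\end{proof}

\section{Saito's Filtrations}

We use the theory of mixed Hodge modules as in \cite{Sa1,Sa2}. The definitions of $b_h$, $m_\alpha(h)$ and the root sequence make sense for a regular function $h$ on any smooth affine variety. The global $b_h$ is the least common multiple of the local ones, and it does not change when $h$ is multiplied by a unit.

Let $h$ be a nonzero regular function on a smooth connected affine variety $X'$ of dimension $n+1$. On $\cO_{X'}[h^{-1},s]h^s$, let $t$ act by $s\mapsto s+1$, and let $\partial_t=-st^{-1}$. This module has the decreasing Kashiwara-Malgrange filtration $V$. For $\beta\in(0,1)\cap\QQ$, the quotient $M^\beta=\Gr_V^\beta$ is a regular holonomic $\cD_{X'}$-module on which $N=s+\beta$ is nilpotent. Its de Rham complex is the summand $\psi_h^\beta$ of $\psi_h(\CC_{X'}[n+1])$ on which $T$ has eigenvalue $e^{-2\pi i\beta}$ \cite{Ka2,Ma2}. We give $M^\beta$ the two increasing filtrations induced by
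\[
F_p=\sum_{0\le j\le p}\cO_{X'}\,\partial_t^jh^s\qquad\text{and}\qquad G_p=\cD_{X'}[s]\,h^{s-p}.
\]
The following observation underlies the results of \cite{Sa3}.

\begin{lem}\label{lem:FG}
The filtration $G$ on $M^\beta$ is a finite filtration by $N$-stable $\cD$-submodules, and $F_pM^\beta\subset G_pM^\beta$. The minimal polynomial of $N$ on $\Gr^G_pM^\beta$ has degree $m_{\beta+p}(h)$.
\end{lem}

\begin{proof}
The inclusion follows from $\partial_t^jh^s=(-1)^js(s-1)\cdots(s-j+1)h^{s-j}$. Both $G_0$ and the steps of $V$ are finitely generated over $\cD_{X'}\langle s,t\rangle$, and each gives the whole module after $t$ is inverted. So $V^a\subset G_0\subset V^{-a}$ for large $a$. Since $G_p=t^{-p}G_0$, the filtration $G$ is finite on $M^\beta$, and $V$ is finite on $G_p/G_{p-1}$. Hence $\Gr^G_pM^\beta\cong\Gr_V^\beta(G_p/G_{p-1})$ is the generalized $(-\beta)$-eigenspace of $s$ on $G_p/G_{p-1}$. The minimal polynomial of $s$ on $G_p/G_{p-1}$ is $b_h(s-p)$.
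\end{proof}

To keep track of multiplicities we need some linear algebra.

\begin{lem}\label{lem:linear}
Let $H=\bigoplus_pH_p$ be a finite-dimensional graded vector space with an endomorphism $N$ of degree $1$. Let $G$ be a finite increasing filtration by $N$-stable subspaces such that $H_p\subset G_p$. Let $n_p$ be the degree of the minimal polynomial of $N$ on $\Gr^G_pH$. Then for every integer $q$,
\[
\#\{(p,j):\ 0\le j<n_p,\ p+j\ge q\}\le\sum_{p\ge q}\dim H_p .
\]
\end{lem}

\begin{proof}
For a finite-dimensional $\CC[N]$-module $E$, put $r_p(E)=\dim N^{\max\{q-p,0\}}E$. Then $r_{p-1}\le r_p$, and $r_p(K)+r_p(E/K)\le r_p(E)$ for every submodule $K$. Write $H$ as a direct sum of graded cyclic $\CC[N]$-modules, and let $C_a$ be the sum of those generated in degree $a$. Then $C_a\subset G_a$. The left side of the desired inequality is at most $\sum_pr_p(\Gr_p^GH)$, and the right side equals $\sum_ar_a(C_a)$.

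We prove that $\sum_pr_p(\Gr_p^GH)\le\sum_ar_a(C_a)$ for any decomposition $H=\bigoplus_{a\le c}C_a$ into submodules with $C_a\subset G_a$, graded or not. We use induction on $c$, the case $G_c=0$ being trivial. Let $K=C_c\cap G_{c-1}$. Then $G_{c-1}=K\oplus\bigoplus_{a<c}C_a$ and $\Gr_c^GH\cong C_c/K$. Apply the induction hypothesis to $G_{c-1}$, with $C_{c-1}\oplus K$ in place of $C_{c-1}$. The claim follows from $r_c(C_c/K)+r_{c-1}(K)\le r_c(C_c)$.
\end{proof}

Put $\psi_h'=\bigoplus_{0<\beta<1}\psi_h^\beta$. It underlies a mixed Hodge module, which is a direct summand of $\psi_h(\QQ^H_{X'}[n+1])$. So
\begin{equation}\label{eq:H}
H=H^0(X',\psi_h')=\bigoplus_\beta H^\beta,\qquad H^\beta=H^0(X',\psi_h^\beta),
\end{equation}
carries a mixed Hodge structure. The semisimple part of $T$ is an automorphism of this structure, and $N$ is, up to a scalar, a morphism $H\to H(-1)$. The Hodge filtration of the module is the filtration $F$ above, indexed so that $F_p$ induces $F^{n-p}$ on cohomology. For example, $F_0$ corresponds to the forms of top degree $n$ on the fibers of $h$.

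\begin{lem}\label{lem:roots}
Suppose that every simple constituent $S$ of $\psi_h'$ has $H^i(X',S)=0$ for $i\ne0$ and $H^0(X',S)\ne0$. Then for all $\beta\in(0,1)\cap\QQ$ and $q\in\ZZ$,
\[
\#\{(p,j):\ 0\le j<m_{\beta+p}(h),\ p+j\ge q\}\le\dim H^\beta/F^{n-q+1}H^\beta .
\]
\end{lem}

\begin{proof}
For a subquotient $M$ of $M^\beta$, let $I(M)$ be its top de Rham cohomology. Since $X'$ is affine, $I(M)$ is a quotient of $\Gamma(X',\omega_{X'}\otimes M)$. By regularity and the hypothesis, $I$ is exact on these subquotients and sends nonzero modules to nonzero spaces. So $G_pH^\beta=I(G_pM^\beta)$ is a filtration of $H^\beta=I(M^\beta)$, and a power of $N$ vanishes on $\Gr_p^GH^\beta$ if and only if it vanishes on $\Gr_p^GM^\beta$.

Next we check that $F^{n-p}H^\beta\subset G_pH^\beta$. By definition, a class in $F^{n-p}H^\beta$ comes from the hypercohomology of the $p$-th step of a filtered de Rham complex on a compactification of $X'$. On $X'$ this step is a complex of coherent sheaves whose last term is $\omega_{X'}\otimes F_pM^\beta$. As $X'$ is affine, the class is represented by a global section of that term. It lies in $G_pH^\beta$ by Lemma \ref{lem:FG}.

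Let $H=\bigoplus I^{a,b}$ be Deligne's functorial splitting, and put $H_p^\beta=H^\beta\cap\bigoplus_bI^{n-p,b}$. This is a grading of $H^\beta$ in which $N$ has degree $1$ and $F^{n-p}H^\beta=\bigoplus_{i\le p}H_i^\beta$. Now apply Lemmas \ref{lem:FG} and \ref{lem:linear}.
\end{proof}

Finally, we quote two forms of the Thom-Sebastiani theorem. Part (a) is a case of \cite[Theorem 0.8]{Sa3}, and part (b) is a case of \cite{Mas}.

\begin{thm}\label{thm:TS}
Let $f$ be a nonzero regular function on $X$, and let $m\ge2$.

\textup{(a)} At a point $(x,0)$ with $f(x)=0$, the local Bernstein-Sato polynomials satisfy
$m_\gamma(f+z^m)=\max_{1\le\ell<m}m_{\gamma-\ell/m}(f)$.

\textup{(b)} The vanishing cycles of $f+z^m$ are supported on $z=0$ and are isomorphic to
$\varphi_f(\CC_X[n])\otimes\tilde H^0(\{z^m=1\},\CC)$, compatibly with the monodromies. On stalks this is the join decomposition of the Milnor fiber, and $z\mapsto\zeta z$ acts through the second factor.
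\end{thm}

\section{The Main Results}

\begin{thm}\label{thm:general}
Let $(\Xb,P)$ be admissible. For every nonzero $f\in W$ and every $\gamma\in\RR$,
\[
\#\{j:\eta_j(f)>\gamma\}\le\mu(n)-\mu(\gamma).
\]
\end{thm}

\begin{proof}
We may assume that $\tilde b_f\ne1$.

\emph{Step 1: the choice of $g$ and $m$.} For each root $-\alpha$ of $\tilde b_f$, choose a point of $X$ at which its local multiplicity is $m_\alpha(f)$. Choose a transversal $g\in W$ that is nonzero at these points and satisfies Lemma \ref{lem:twist} for each of the finitely many simple constituents of $\varphi_f(\CC_X[n])$. Let $\Lambda$ be the union of the resulting finite sets. Let $m$ be any prime larger than the coefficients of $P$, the denominators of the roots of $b_f$, and the orders of the roots of unity in $\Lambda$. The eigenvalues of $T$ on $\varphi_f(\CC_X[n])$ are exponentials of roots of $b_f$, so their orders are prime to $m$. Put
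\[
X'=U_g\times\Af^1,\qquad h=\frac{f+z^m}{g}.
\]
For $1\le\ell<m$, let $J_\ell$ be the set of rational $\beta\in(0,1)$ such that the denominator of $\beta-\ell/m$ is prime to $m$. These sets are disjoint. All singular points of $h=0$ lie on $z=0$, so Theorem \ref{thm:TS}(a) gives
\begin{equation}\label{eq:mult}
m_{\alpha+\ell/m}(h)=m_\alpha(f)
\end{equation}
for every $\alpha$ with denominator prime to $m$.

\emph{Step 2: the nearby cycles of $h$.} Locally, a branch of $\log g$ identifies the nearby cycles of $h$ with those of $f+z^m$. A change of branch composes this identification with a power of $T$. On the subquotients $\ker N^{i+1}/\ker N^i$ of $\psi_h^\beta$ the monodromy is a scalar, so these subquotients are obtained from those for $f+z^m$ by tensoring with $L_\lambda$, where $\lambda=e^{\pm2\pi i\beta}$. Nearby and vanishing cycles agree for eigenvalues other than $1$. By Theorem \ref{thm:TS}(b), we conclude that $\psi_h^\beta=0$ unless $\beta$ lies in some $J_\ell$, and that every simple constituent of $\psi_h^\beta$ is a sheaf $S\otimes L_\lambda$ on $U_g\times\{0\}$, with $S$ a constituent of $\varphi_f(\CC_X[n])$.

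The order of $\lambda$ is divisible by $m$, so $\lambda\notin\Lambda$. By Lemma \ref{lem:twist}, the hypothesis of Lemma \ref{lem:roots} holds. By the same lemma and induction on the length, the map
\begin{equation}\label{eq:clean}
H^0_c(X',\psi_h')\longrightarrow H^0(X',\psi_h')=H
\end{equation}
is an isomorphism.

We claim that, in the notation of \eqref{eq:H},
\begin{equation}\label{eq:char}
H_{(\ell)}=\bigoplus_{\beta\in J_\ell}H^\beta .
\end{equation}
For the function $z^m$ on the line, the de Rham cohomology of $\Gr_V^{\ell/m}$ is spanned by $z^{\ell-1}(z^m)^s\,dz$, on which $z\mapsto\zeta z$ acts by $\zeta^\ell$. By Theorem \ref{thm:TS}(b), this substitution acts by $\zeta^\ell$ on all stalks of $\psi_h^\beta$ for $\beta\in J_\ell$. It fixes the support pointwise and has finite order, so it acts by $\zeta^\ell$ on $\psi_h^\beta$ itself. This proves \eqref{eq:char}.

\emph{Step 3: comparison with a general fiber.} Let
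\[
\cY=\{(x,z,\varepsilon)\in X\times\Af^1\times\Af^1:\ f(x)+z^m=\varepsilon g(x)\},
\]
and let $Y_\varepsilon$ be its fiber over $\varepsilon$. Let $\iota:\cY\to\overline{\cY}$ be the inclusion into the closure in $\Xb\times\mathbb P^1\times\Af^1$, and let $\pi:\overline{\cY}\to\Af^1$ be the projective map given by $\varepsilon$. Consider the complex of mixed Hodge modules $K=\iota_*\QQ^H_{\cY}[n+1]$ and the mixed Hodge structure
\[
H_{\lim}=H^0(\pi^{-1}(0),\psi_\pi K).
\]
The open subset $g\ne0$ of $\cY$ is $X'$, and $\pi$ restricts to $h$ on it. So there are natural maps
\[
H^0_c\bigl(X',\psi_h\QQ^H_{X'}[n+1]\bigr)\longrightarrow H_{\lim}\longrightarrow
H^0\bigl(X',\psi_h\QQ^H_{X'}[n+1]\bigr),
\]
whose composition forgets supports. Since \eqref{eq:clean} is onto, restriction followed by projection is a surjective morphism of mixed Hodge structures $H_{\lim}\to H$. It commutes with $z\mapsto\zeta z$.

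Nearby cycles commute with proper direct image. By generic base change, $H_{\lim}$ is therefore the limit at $\varepsilon=0$ of the variation of mixed Hodge structure with general fiber $H^n(Y_\varepsilon)$. The dimensions of the steps of the Hodge filtration on each eigenspace of $z\mapsto\zeta z$ are preserved in the limit. For general $\varepsilon$ the function $f-\varepsilon g$ is transversal, because $g$ is. Thus Lemma \ref{lem:cover} gives, for every integer $q$,
\begin{equation}\label{eq:limit}
\dim(H/F^{n-q+1})_{(\ell)}\le\dim\bigl(H^n(Y_\varepsilon,\CC)/F^{n-q+1}\bigr)_{(\ell)}=\mu(n)-\mu(q-\ell/m).
\end{equation}

\emph{Step 4: conclusion.} Fix $q$ and $\ell$, and let $\gamma=q-\ell/m$. For a root $-\alpha$ of $\tilde b_f$, write $\alpha+\ell/m=\beta+p$ with $\beta\in J_\ell$ and $p\in\ZZ$. For an integer $j$, we have $\alpha+j>\gamma$ if and only if $p+j\ge q$. By \eqref{eq:mult},
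\[
\#\{j:\eta_j(f)>\gamma\}=\sum_{\beta\in J_\ell}\#\{(p,j):\ 0\le j<m_{\beta+p}(h),\ p+j\ge q\}.
\]
By Lemma \ref{lem:roots}, \eqref{eq:char} and \eqref{eq:limit}, this is at most $\mu(n)-\mu(\gamma)$. As $m$ runs over all large primes, the numbers $q-\ell/m$ form a dense subset of $\RR$. Both sides of the asserted inequality are right-continuous in $\gamma$, so it holds everywhere.
\end{proof}

We now return to polynomials over an arbitrary field $k$ of characteristic $0$.

\begin{thm}\label{thm:newton}
Let $\Delta\subset\RR^n_{\ge0}$ be a convex lattice polytope containing $0,2e_1,\dots,2e_n$. Let $f\in R_n(k)$ be any nonzero polynomial whose exponents lie in $\Delta$. Then
\[
\deg\tilde b_f\le\mu_\Delta\qquad\text{and}\qquad\eta_j(f)\le\sigma_j(\Delta)\quad(1\le j\le\deg\tilde b_f).
\]
\end{thm}

\begin{proof}
By Theorem \ref{thm:general} and Lemma \ref{lem:toric}, $\#\{j:\eta_j(f)>\gamma\}\le\#\{j:\sigma_j(\Delta)>\gamma\}$ for all $\gamma$. Take $\gamma<0$ for the first assertion and $\gamma=\sigma_j(\Delta)$ for the second.
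\end{proof}

\begin{rem}
It would not be enough to assume that $\Delta$ contains $0,e_1,\dots,e_n$. The triangle with vertices $0,e_1,2e_2$ has Newton number $0$, while $f=x_2^2$ has $\tilde b_f=s+\frac12$.
\end{rem}

\begin{cor}\label{cor:fermat}
The inequalities \eqref{eq:main} hold for every nonzero $f\in R_n(k)$ of degree at most $d$.
\end{cor}

\begin{proof}
If $d=1$, then $\tilde b_f=1$. If $d\ge2$, apply Theorem \ref{thm:newton} and \eqref{eq:simplex} with all $a_i=d$.
\end{proof}

The last theorem estimates the length of the list produced by the algorithm of \cite{Le}. Its lower bound uses the way roots shift under deformations of $\sum x_i^{a_i}$, which was studied for plane curves in \cite{CN}.

\begin{thm}\label{thm:count}
There is an absolute constant $C$ such that
\[
|B(n,d)|\le C\,\bigl(2e(n+1)\bigr)^{(d-1)^n}
\]
for all $n$ and $d$. For each $n\ge2$ there is $c_n>0$ such that $|B(n,d)|\ge2^{c_nd^{n-1}}$ for all large $d$.
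\end{thm}

\begin{proof}
Put $\mu=(d-1)^n$. The numbers $e^{-2\pi i\alpha}$ with $b_f(-\alpha)=0$ are the eigenvalues of the monodromy on the rational nearby cycles \cite{Ka2,Ma2}, so they form a Galois-stable set. Since $\deg\tilde b_f\le\mu$, the set $Q$ of denominators of the roots of $\tilde b_f$ satisfies $\sum_{q\in Q}\phi(q)\le\mu$, where $\phi$ is Euler's function. There are at most $2^\mu\prod_{q\ge1}(1+2^{-\phi(q)})$ such sets, and the product converges. For each $Q$, at most $n\mu$ numbers in $(0,n)$ have their denominator in $Q$. This leaves at most $\binom{n\mu+\mu}{\mu}\le(e(n+1))^\mu$ choices for $\tilde b_f$, and proves the upper bound.

For the lower bound, let $d$ be large. As in Example \ref{ex:BP}, choose pairwise coprime $a_i$ with $d/(2n)\le a_i\le d/n$. Put
\[
\rho(w)=\sum_i w_i/a_i,\qquad\Pi=\prod_i\{1,\dots,a_i-1\},\qquad\mathbf 1=(1,\dots,1).
\]
Let $\mathcal A$ be the set of vectors $(a_1,\dots,a_n)-2\cdot\mathbf 1-v$ with $v\in\NN^n$ and $\sum v_i=\lfloor d/(8n)\rfloor$. It has at least $c_nd^{n-1}$ elements. Each $u\in\mathcal A$ has positive entries, $\sum u_i\le d$, and $\rho(u)>n-\frac12$. For $A\subset\mathcal A$ let
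\[
f=\sum_ic_ix_i^{a_i}+\sum_{u\in A}c_ux^u,\qquad\Xi=\Pi\cap(A+\ZZ_{>0}^n),
\]
with general coefficients. By Bertini's theorem, the origin is the only singular point of $f=0$. We claim that the roots of $\tilde b_f(-s)$ are the numbers $\rho(w)-1$ for $w\in\Xi$ and $\rho(w)$ for $w\in\Pi\setminus\Xi$. Since $\rho$ is injective modulo $\ZZ$ on $\Pi$, it will follow that $b_f$ determines $\Xi$. The minimal elements of $\Xi$ form $A+\mathbf 1$, so distinct subsets $A$ will give distinct $b_f$.

Let $H''$ be the formal Brieskorn lattice of $f$ at the origin. Put $b=\partial_t^{-1}$ and $\theta=\partial_tt$, so that $\theta b=b(\theta+1)$. For $w\in\ZZ^n_{>0}$ let $\omega_w=[x^{w-\mathbf 1}dx]\in H''$. As $f$ is semi-quasihomogeneous, the $\omega_w$ with $w\in\Pi$ form a basis over $\CC[[b]]$. By Malgrange's theorem \cite{Ma1}, $\tilde b_f$ is the minimal polynomial of $-\theta$ on $\widetilde H/b\widetilde H$, where $\widetilde H=\sum_{j\ge0}\theta^jH''$. The relations $[\xi\,\partial_if\,dx]=b[\partial_i\xi\,dx]$ give
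\begin{align}
c_ia_i\,\omega_w&=(w_i-a_i)\,b\,\omega_{w-a_ie_i}-\sum_{u\in A}c_uu_i\,\omega_{w+u-a_ie_i}\qquad(w_i\ge a_i),\label{eq:red}\\
\theta\omega_w&=\rho(w)\,\omega_w+\sum_{u\in A}c_u(1-\rho(u))\,b^{-1}\omega_{w+u}.\label{eq:theta}
\end{align}
In \eqref{eq:red} the first term on the right is omitted when $w_i=a_i$.

Give $b^j\omega_v$ the weight $\rho(v)+j$. The first term on the right of \eqref{eq:red} has weight $\rho(w)$, and the others have weight greater than $\rho(w)+\frac12$. By iteration, every $\omega_w$ is a series in the $b^j\omega_v$, $v\in\Pi$, $j\ge0$, of weight at least $\rho(w)$. Since $\rho<n$ on $\Pi$, we obtain (i) below, and (ii) follows from (i) and \eqref{eq:red}.
\begin{enumerate}
\item[(i)] If $\rho(w)\ge n+j-1$, then $\omega_w\in b^jH''$.
\item[(ii)] If $w\notin\Pi$ and $\rho(w)>n-\frac12$, then $\omega_w\in bH''$.
\end{enumerate}

Let $E$ be the $\CC$-span of the $b^{-1}\omega_v$ with $v\in\Xi$. By \eqref{eq:theta} and (ii), $\theta H''\subset H''\oplus E$. For $v\in\Xi$ and $u\in A$ we have $\rho(v+u)>2n-1\ge n+1$. So (i) gives
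\[
\theta b^{-1}\omega_v\equiv(\rho(v)-1)\,b^{-1}\omega_v\pmod{H''}.
\]
Hence $\widetilde H=H''\oplus E'$, where $E'\subset E$ is stable under a diagonal operator with distinct eigenvalues. Thus $E'$ is spanned by some of the $b^{-1}\omega_v$. Each $b^{-1}\omega_v$ with $v\in\Xi$ has a nonzero coefficient in some instance of \eqref{eq:theta}, so $E'=E$.

The space $\widetilde H/b\widetilde H$ therefore has a basis consisting of the $b^{-1}\omega_w$ for $w\in\Xi$ and the $\omega_w$ for $w\in\Pi\setminus\Xi$. Order this basis by weight. By \eqref{eq:theta}, the matrix of $\theta$ is triangular, with the weights on the diagonal. This proves the claim.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CN} P.~Cassou-Nogu\`es, \emph{\'Etude du comportement du polyn\^ome de Bernstein lors d'une d\'eformation \`a $\mu$-constant de $X^a+Y^b$ avec $(a,b)=1$}, Compositio Math. 63 (1987), 291--313.

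\bibitem{CLS} D.~Cox, J.~Little, H.~Schenck, \emph{Toric varieties}, Grad. Stud. Math. 124, Amer. Math. Soc., 2011.

\bibitem{DK} V.~Danilov, A.~Khovanskii, \emph{Newton polyhedra and an algorithm for computing Hodge-Deligne numbers}, Math. USSR-Izv. 29 (1987), 279--298.

\bibitem{De} P.~Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem{Do} A.~Douai, \emph{A note on the toric Newton spectrum of a polynomial}, arXiv:1810.03901.

\bibitem{ESY} H.~Esnault, C.~Sabbah, J.-D.~Yu, \emph{$E_1$-degeneration of the irregular Hodge filtration}, J. Reine Angew. Math. 729 (2017), 171--227.

\bibitem{EV} H.~Esnault, E.~Viehweg, \emph{Lectures on vanishing theorems}, DMV Seminar 20, Birkh\"auser, 1992.

\bibitem{GL} O.~Gabber, F.~Loeser, \emph{Faisceaux pervers $\ell$-adiques sur un tore}, Duke Math. J. 83 (1996), 501--606.

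\bibitem{Ka1} M.~Kashiwara, \emph{$B$-functions and holonomic systems}, Invent. Math. 38 (1976), 33--53.

\bibitem{Ka2} M.~Kashiwara, \emph{Vanishing cycle sheaves and holonomic systems of differential equations}, Lecture Notes in Math. 1016, Springer, 1983, 134--142.

\bibitem{Ko} A.~Kouchnirenko, \emph{Poly\`edres de Newton et nombres de Milnor}, Invent. Math. 32 (1976), 1--31.

\bibitem{Le} A.~Leykin, \emph{Definitive computation of Bernstein-Sato polynomials}, arXiv:math/0003155.

\bibitem{Ly} G.~Lyubeznik, \emph{On Bernstein-Sato polynomials}, Proc. Amer. Math. Soc. 125 (1997), 1941--1944.

\bibitem{Ma1} B.~Malgrange, \emph{Le polyn\^ome de Bernstein d'une singularit\'e isol\'ee}, Lecture Notes in Math. 459, Springer, 1975, 98--119.

\bibitem{Ma2} B.~Malgrange, \emph{Polyn\^omes de Bernstein-Sato et cohomologie \'evanescente}, Ast\'erisque 101--102 (1983), 243--267.

\bibitem{Mas} D.~Massey, \emph{The Sebastiani-Thom isomorphism in the derived category}, Compositio Math. 125 (2001), 353--362.

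\bibitem{NS} A.~N\'emethi, C.~Sabbah, \emph{Semicontinuity of the spectrum at infinity}, Abh. Math. Sem. Univ. Hamburg 69 (1999), 25--35.

\bibitem{Sab} C.~Sabbah, \emph{Hypergeometric periods for a tame polynomial}, Port. Math. 63 (2006), 173--226.

\bibitem{Sa1} M.~Saito, \emph{Modules de Hodge polarisables}, Publ. Res. Inst. Math. Sci. 24 (1988), 849--995.

\bibitem{Sa2} M.~Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. 26 (1990), 221--333.

\bibitem{Sa3} M.~Saito, \emph{On microlocal $b$-function}, Bull. Soc. Math. France 122 (1994), 163--184.

\bibitem{St} J.~Steenbrink, \emph{Semicontinuity of the singularity spectrum}, Invent. Math. 79 (1985), 557--565.

\bibitem{Va} A.~Varchenko, \emph{On semicontinuity of the spectrum and an upper bound for the number of singular points of projective hypersurfaces}, Soviet Math. Dokl. 27 (1983), 735--739.

\bibitem{Wa} U.~Walther, \emph{Bernstein-Sato polynomial versus cohomology of the Milnor fiber for generic hyperplane arrangements}, Compos. Math. 141 (2005), 121--145.

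\end{thebibliography}

\end{document}
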